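\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,paralist}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step~#1}.}
\numberwithin{equation}{section}

\title{Gumbel Fluctuations of the Extremes of\\ Nonlinear Stochastic Heat Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the stochastic heat equation on the line with space-time white noise, constant initial data and an arbitrary Lipschitz coefficient that does not vanish at the initial value. We prove that its maximum over $[0,N]$ has Gumbel fluctuations as $N\to\infty$ along a set of logarithmic density one. The centering and scale are given by one formula in terms of the one-point law. The highest peaks form a Poisson process, and their profiles are independent Bessel processes whose law does not depend on the coefficient. For the minimum of the KPZ equation with flat initial data, these limits hold along all $N$, with scale of order $(\log N)^{-3/5}$. The proof uses no exact formula. It combines monotonicity in the convex order with a Gaussian approximation of the last layer of the noise that remains valid far in the tail.
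\end{abstract}

\section{Introduction}

\subsection{Extremes over a long interval}
Let $\dot W$ be space-time white noise, and let $u$ be the mild solution of
\begin{equation}\label{eq:SHE}
\partial_su=\tfrac12\partial_x^2u+\sigma(u)\dot W,\qquad u(0,\cdot)\equiv u_0,\qquad x\in\R.
\end{equation}
Our only assumption is that $\sigma:\R\to\R$ is Lipschitz and $\sigma(u_0)>0$. When $\sigma(r)=r$ and $u_0=1$, the field $\log u$ solves the Kardar--Parisi--Zhang (KPZ) equation with flat initial data. We fix $t>0$ and study the extreme values of the stationary process $u(t,\cdot)$ on $[0,N]$.

Conus, Joseph and Khoshnevisan~\cite{CJK} showed that their size depends strongly on $\sigma$. The maximum has order $(\log N)^{1/2}$ if $\sigma$ lies between two positive constants, while its logarithm has order $(\log N)^{2/3}$ if $\sigma$ is linear. In the linear case, X.~Chen~\cite{XChen} found the leading constant, and Pu~\cite{Pu} recently found the leading term of the minimum. Hong~\cite{Hong} obtained a two-term almost-sure expansion for super-Brownian motion. None of these results reaches the scale of the fluctuations. For the Airy$_1$ process, the long-time limit of the flat KPZ equation, L.~Chen and Pu~\cite{CP} proved a Gumbel limit for the maximum by means of Fredholm determinants; see also~\cite{FL}.

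We show that the Gumbel law is universal for~\eqref{eq:SHE}. Let $J$ be the component of $\{\sigma>0\}$ containing $u_0$. The strict comparison principle~\cite{Mueller,Shiga} keeps $u$ in $J$. Put
\[
\Theta(r):=\int_{u_0}^r\frac{dy}{\sigma(y)},\qquad h(x):=\Theta(u(t,x)),\qquad \mathcal M_N:=\max_{0\le x\le N}h(x).
\]
Since $\sigma$ is Lipschitz, $\Theta$ maps $J$ onto $\R$. For the KPZ equation, $\Theta=\log$. Define the quantiles
\[
q(\ell):=\inf\{m:\Pp(h(0)>m)\le e^{-\ell}\},\qquad \ell>0,
\]
and the normalization
\begin{equation}\label{eq:ab}
b_N:=q(\log N+1)-q(\log N),\qquad \ell_N:=\log\frac{N}{2b_N^2},\qquad a_N:=q(\ell_N).
\end{equation}

\begin{theorem}\label{thm:gumbel}
There is a Borel set $\cN\subset(1,\infty)$ with
\begin{equation}\label{eq:density}
\int_{[1,R]\setminus\cN}\frac{dN}N=O\bigl((\log R)^{299/300}\bigr)\qquad(R\to\infty)
\end{equation}
such that, as $N\to\infty$ in $\cN$, we have $b_N\to0$ and
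\[
\Pp\left\{\frac{\mathcal M_N-a_N}{b_N}\le z\right\}\longrightarrow e^{-e^{-z}},\qquad z\in\R.
\]
If $q$ is concave on a half-line, then $\cN$ can be taken to contain all large $N$.
\end{theorem}

The maximum of $u(t,\cdot)$ itself has the same limit, with centering $\Theta^{-1}(a_N)$ and scale $b_N\,\sigma(\Theta^{-1}(a_N))$; see~\eqref{eq:psi}. Minima are also covered, because $-u$ solves~\eqref{eq:SHE} with coefficient $\sigma(-\,\cdot)$ and noise $-\dot W$. For the KPZ minimum, no exceptional set is needed.

\begin{theorem}\label{thm:KPZ}
Let $\sigma(r)=r$ and $u_0=1$. Define $q,a_N,b_N$ as above from $h=-\log u(t,\cdot)$. Then, for every $z\in\R$,
\[
\lim_{N\to\infty}\Pp\Bigl\{\min_{0\le x\le N}\log u(t,x)\ge-a_N-b_Nz\Bigr\}=e^{-e^{-z}}.
\]
With $\gamma_t:=\bigl(15\pi\sqrt t/(8\sqrt2)\bigr)^{2/5}$, we have $q(\ell)\sim\gamma_t\ell^{2/5}$ and
\[
b_N\sim\frac{2\gamma_t}{5(\log N)^{3/5}},\qquad
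a_N-q(\log N)\sim\frac{12\gamma_t}{25}\,\frac{\log\log N}{(\log N)^{3/5}}.
\]
Proposition~\ref{prop:tail} and Theorem~\ref{thm:poisson} below hold for this $h$ along all $N$.
\end{theorem}

The asymptotic for $q$ is Pu's lower-tail theorem~\cite[Theorem 1.2]{Pu}. It is used only to evaluate the constants.

\subsection{A universal tail over a fixed interval}
For general $\sigma$, no sharp asymptotic for the one-point tail is available. We can nevertheless compare it exactly with the tail of the maximum.

\begin{proposition}\label{prop:tail}
For every fixed $A>0$ and $z\in\R$, as $N\to\infty$ in $\cN$,
\[
\Pp\{\mathcal M_A>a_N+b_Nz\}\sim\frac{A}{2b_N^2}\,\Pp\{h(0)>a_N+b_Nz\}\sim\frac{Ae^{-z}}N .
\]
\end{proposition}

\paragraph{The normalization.}
The number $1/b_N$ is the hazard rate of $h(0)$ near $a_N$. Thus, maximizing over a unit interval multiplies the tail by one half of the squared hazard rate. This explains~\eqref{eq:ab}. The Airy$_1$ process has twice the local variance of $h$, and its hazard rate at a high level $M$ is asymptotic to $2\sqrt{2M}$. The same rule then predicts the factor $8M$, which is the one computed in~\cite{CP}.

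\subsection{The joint profile of the highest peaks}
Chen and Pu~\cite[Section 1.5]{CP} ask about the joint local profile of the Airy$_1$ process near several extreme peaks. We answer the corresponding question for~\eqref{eq:SHE}. Call $x$ a \emph{peak} if it is the leftmost maximizer of $h$ on $[x-1,x+1]$. Let $\mathcal R_+$ and $\mathcal R_-$ be independent copies of the norm of a three-dimensional Brownian motion started at $0$ with a drift of length $1/2$. Let $\mathbf Q$ be the law on $C(\R)$ of the function equal to $-\mathcal R_\pm(|x|)$ for $\pm x\ge0$.

\begin{theorem}\label{thm:poisson}
As $N\to\infty$ in $\cN$, the points
\[
\left(\frac xN,\ \frac{h(x)-a_N}{b_N},\ \frac{h(x+b_N^2\,\cdot)-h(x)}{b_N}\right),\qquad x\in[0,N]\text{ a peak},
\]
converge in law to a Poisson process with intensity $dx\otimes e^{-y}dy\otimes\mathbf Q$. The convergence holds on $[0,1]\times(z,\infty)\times C(\R)$ for every $z$, with the locally uniform topology on $C(\R)$.
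\end{theorem}

\subsection{From the last layer to the limit}
Over a short time, the solution is well approximated by that of the equation with additive noise; see, for example,~\cite{FKM}. We need this approximation on an event of probability $1/N$, and we need it without knowing the tail. Its error under the unconditioned law is too large for this purpose.

The main tool is that spatial averages of $u(s,\cdot)$ increase with $s$ in the convex order. We use this in three ways.

First, it shows that the field is unlikely to lie well above the extreme level shortly before time $t$. A stopping argument then gives the Gaussian approximation with a small \emph{relative} error. A Gaussian convolution is log-convex up to a quadratic term, so $q$ is almost convex on short windows. Its increments lie between two powers of $\ell$, and therefore cannot keep growing. Hence $q$ is almost linear on most windows. These windows define $\cN$.

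Second, the monotonicity reverses Jensen's inequality for the heat flow, up to a small error. This forces the earlier noise to contribute an almost constant function near a high point. The shape of the peak then comes from a Gaussian computation.

Third, it excludes very thin peaks, which could affect the maximum while being invisible in the one-point law.

\subsection{Contribution and further questions}
For constant $\sigma$ the field is Gaussian, and the Gumbel limit is a case of Pickands' theory~\cite{Pickands}. To our knowledge, the following results are new.
\begin{enumerate}[(i)]
\item A limit law for the extremes of~\eqref{eq:SHE} with a nonlinear coefficient, together with the universal tail formula and peak profile.
\item The fluctuations of the minimum of the KPZ equation.
\end{enumerate}

Several ingredients come from earlier work. The convex-order lemma is proved by the method of Cox, Fleischmann and Greven~\cite{CFG}, which was brought to stochastic heat equations in~\cite{JKM,CK}. A Gaussian last step was used by Fournier and Printems~\cite{FP} to study densities. Our a priori tail bound follows Mueller's iteration~\cite{Mueller}. The limiting local measure is that of Brown and Resnick~\cite{BR}, and its Bessel description is in~\cite{EI}. Related peak shapes appear in~\cite{GH,LZ} for integrable models conditioned on a large value at one point.

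We do not know whether the exceptional set can be removed for every Lipschitz $\sigma$. The proof does not exclude rare levels at which the hazard rate drops abruptly. We also do not give a closed form for $a_N$, which would require a sharp expansion of the one-point tail.

Section~\ref{sec:layer} proves the Gaussian approximation, and Section~\ref{sec:regular} constructs $\cN$. Section~\ref{sec:local} treats the local profile and anti-clustering. Section~\ref{sec:pf} proves the results stated above. The appendices contain the proofs of the auxiliary lemmas.

\section{The last layer of the noise}\label{sec:layer}

\subsection{Conventions and basic estimates}
Let $p_s$ be the centered Gaussian density of variance $s$, let $P_s$ be convolution with $p_s$, and let $(\mathcal F_s)$ be the filtration of the noise. Let $L\ge1$ be a Lipschitz constant of $\sigma$. Constants $c,C$ may depend on $t,\sigma,u_0$ and on parameters declared to be fixed.

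Given a level $m\in\R$, put
\[
M:=\Theta^{-1}(m),\qquad v:=\frac{u-M}{\sigma(M)}.
\]
Then $v$ solves~\eqref{eq:SHE} with an $L$-Lipschitz coefficient $\tilde\sigma$ such that $\tilde\sigma(0)=1$. Since $\log\sigma\circ\Theta^{-1}$ is $L$-Lipschitz, we have $v(t,x)=\psi(h(x)-m)$, where
\begin{equation}\label{eq:psi}
\psi(0)=0,\qquad e^{-L|y|}\le\psi'(y)\le e^{L|y|};\qquad\text{also}\quad |M|+\sigma(M)^{-1}\le Ce^{L|m|}.
\end{equation}
The next four lemmas are proved in the appendices.

\begin{lemma}\label{lem:convex}
If $\phi$ is convex and Lipschitz and $r\ge0$, then $s\mapsto\Ee\,\phi(P_ru(s)(0))$ is nondecreasing.
\end{lemma}

\begin{lemma}\label{lem:moment}
Let $x\in\R$ and $0\le s<s'\le t'\le t$. Put
\[
X_s:=P_{t'-s}v(s)(x),\quad Q_s:=P_{t'-s}|v(s)|(x),\quad Z_{s,s'}:=\int_s^{s'}\!\!\int_\R p_{t'-r}(x-y)\,W(dr\,dy).
\]
There are $c_0,C_0>0$, depending only on $L$, with the following property. If $k\ge2$ and $\beta:=k^{1/2}(s'-s)^{1/4}\le c_0$, then, with conditional probability at least $1-2e^{-k}$ given $\mathcal F_s$,
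\[
|X_{s'}-X_s|\le C_0\beta(1+Q_s),\qquad |X_{s'}-X_s-Z_{s,s'}|\le C_0\beta(\beta+Q_s).
\]
\end{lemma}

For an interval $I$, let $u^I$ solve~\eqref{eq:SHE} with $\dot W$ replaced by $\mathbf 1_I(x)\dot W$.

\begin{lemma}\label{lem:loc}
For bounded $I$, $\|u(t,x)-u^I(t,x)\|_2\le Ce^{-\operatorname{dist}(x,I^c)}$. For $I=[-\ell^2,\ell^2]$ and $\ell\ge1$,
\[
\Pp\Bigl\{\max_{|x|\le1}|u(t,x)-u^I(t,x)|>e^{-\ell}\Bigr\}\le Ce^{-3\ell}.
\]
\end{lemma}

\begin{lemma}\label{lem:apriori}
The law of $h(0)$ has no atoms, and $|q(\ell)|\le C\ell^{2/3}$ for $\ell\ge1$.
\end{lemma}

\subsection{Gaussian approximation at a steep level}
Call $\ell$ \emph{steep} if
\[
q(\ell+j)-q(\ell)\le j\ell^{-1/4}\qquad\text{for all real }j\ge\ell^{1/100}.
\]
In the rest of this section, $\ell$ is large and steep, and $m=q(\ell)$. Put
\[
y_j:=\psi(q(\ell+j)-m),\qquad \Pi(a):=\Ee(v(t,0)-a)_+ .
\]
Then $\Pp(v(t,0)>y_j)=e^{-\ell-j}$. For $i\ge0$ we have $y_i\le\rho_ie^{L\rho_i}$, where $\rho_i=(i+\ell^{1/100})\ell^{-1/4}$. Since $\Pi(y_j)\le\int_j^\infty y_ie^{-\ell-i}\,di$, it follows that
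\begin{equation}\label{eq:Pi}
\Pi(y_j)\le e^{-\ell-j}\quad(0\le j\le\ell^{1/25}),\qquad \Pi(\ell^{-1/5})\le e^{-\ell-\ell^{1/25}}.
\end{equation}
Jensen's inequality, stationarity and Lemma~\ref{lem:convex} give, for $s\le t$ and $r\ge0$,
\begin{equation}\label{eq:past}
\Ee(P_rv(s)(x)-a)_+\le\Ee\,P_r(v(s)-a)_+(x)\le\Pi(a).
\end{equation}

\begin{proposition}\label{prop:layer}
There is $c_1\in(0,1)$ with the following property. Let $\ell^{-20}\le\delta\le\alpha\le1/3$, $k\ge2$ and $0<\tau\le t$ satisfy $k^{1/2}\tau^{1/4}\le c_1\delta$. In the notation of Lemma~\ref{lem:moment} with $t'=t$ and $x=0$, put $X:=X_{t-\tau}$ and $Z:=Z_{t-\tau,t}$. Outside an event of probability at most
\[
\mathcal E:=\ell^C\bigl(\Pi(\alpha)+e^{-k}\,\Pp(v(t,0)>-3\delta)\bigr)+e^{-2\ell},
\]
the following hold:
\begin{enumerate}[(i)]
\item if $v(t,0)\ge-\delta$, then $X>-2\delta$;
\item if $X>-2\delta$, then $|v(t,0)-X-Z|\le\delta\alpha$.
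\end{enumerate}
\end{proposition}

\begin{proof}
Divide $[t-\tau,t]$ into $n=\lceil\ell^{84}\rceil$ equal steps with endpoints $s_0<\dots<s_n$. Write $X_j,Q_j$ for $X_{s_j},Q_{s_j}$, so that $X_n=v(t,0)$.

\step1 We discard three events. By~\eqref{eq:past} and Markov's inequality, outside probability $(n+1)\Pi(\alpha)/\alpha$ we have $P_{t-s_j}v(s_j)_+(0)\le2\alpha$ for every $j$. Since $|v|=2v_+-v$, this gives
\begin{equation}\label{eq:Qj}
Q_j\le4\alpha-X_j .
\end{equation}
Next apply Lemma~\ref{lem:moment} to each step, with $3\ell$ in place of $k$. Here $\beta=O(\ell^{-41/2})=o(\delta)$. Outside a further event of probability $e^{-2\ell}$, we get
\begin{equation}\label{eq:onestep}
X_{j+1}\le X_j+\frac\delta8(3-X_j),\qquad 0\le j<n .
\end{equation}
Finally, let $B_j:=\{X_j>-2\delta,\ Q_j\le6\alpha\}$. By~\eqref{eq:past} and $\Pi(0)\le e^{-\ell}$,
\[
\Pp(B_j)\le\delta^{-1}\Pi(-3\delta)\le2\delta^{-1}\Pp(v(t,0)>-3\delta).
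\]
Apply Lemma~\ref{lem:moment} on $[s_j,t]$ with the given $k$, and choose $c_1$ small. Outside probability $2e^{-k}\sum_j\Pp(B_j)$, we have for every $j<n$
\begin{equation}\label{eq:finish}
|X_n-X_j|<\delta/2\quad\text{and}\quad|X_n-X_j-Z_{s_j,t}|\le\delta\alpha\qquad\text{on }B_j .
\end{equation}
The discarded events have total probability at most $\mathcal E$.

\step2 By~\eqref{eq:Qj}, $X_j>-2\delta$ implies $B_j$. So (ii) is the case $j=0$ of~\eqref{eq:finish}. Suppose that $X_0\le-2\delta$ and $X_n\ge-\delta$, and let $j$ be the first index with $X_j>-2\delta$. The right side of~\eqref{eq:onestep} is increasing in the starting value, so $X_j\le-3\delta/2$. Then $j<n$ and $X_n-X_j\ge\delta/2$, which contradicts~\eqref{eq:finish}. This proves (i).
\end{proof}

The variable $Z$ is independent of $X$ and is centered Gaussian with variance $\sqrt{\tau/\pi}$. With $\Gamma(z):=\Pp(X>-2\delta,\ X+Z>z)$, the proposition gives
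\begin{equation}\label{eq:sandwich}
\Gamma(z+\delta\alpha)-\mathcal E\le\Pp(v(t,0)>z)\le\Gamma(z-\delta\alpha)+\mathcal E,\qquad z\ge-\delta .
\end{equation}

We call a quantity \emph{negligible} if it is $O(\ell^{-K})$ for every $K$. We call an event $B$ negligible if $e^\ell\Pp(B)$ is negligible. All such bounds below are uniform, so we may take unions of polynomially many negligible events. The next lemma, proved in Appendix~\ref{app:aux}, reduces maxima to polynomially many points.

\begin{lemma}\label{lem:modulus}
Outside a negligible event,
\[
|v(t,x)-v(t,x')|\le\ell^{-12}(1+|v(t,x)|)\qquad\text{for all }x,x'\in[-1,1]\text{ with }|x-x'|\le\ell^{-56}.
\]
\end{lemma}

\section{Regularity of the one-point tail}\label{sec:regular}

\subsection{Approximate convexity of the quantiles}
\begin{lemma}\label{lem:width}
For every large steep $\ell$, we have $q(\ell+\ell^{1/200})-q(\ell)\ge\ell^{-10}$.
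\end{lemma}

\begin{proof}
Suppose not. Take $j=\ell^{1/200}$, $\delta=\alpha=\ell^{-5}$, $k=2\ell$ and $k^{1/2}\tau^{1/4}=c_1\delta$. Then $y_j\le2\delta^2$, so $\mathcal E=o(e^{-\ell})$ by~\eqref{eq:Pi}. Using~\eqref{eq:sandwich} at $z=0$ and $z=2\delta^2$, we obtain
\[
\Gamma(-\delta^2)\ge(1-o(1))e^{-\ell},\qquad\Gamma(3\delta^2)=o(e^{-\ell}).
\]
The variance of $Z$ is $c\delta^2/\ell$, so its hazard rate on $(-\infty,3\delta]$ is at most $C\ell/\delta$. Conditioning on $X>-2\delta$ gives $\Gamma(3\delta^2)\ge e^{-C\ell\delta}\,\Gamma(-\delta^2)$. Since $\ell\delta\to0$, this is a contradiction.
\end{proof}

\begin{lemma}\label{lem:almostconvex}
Let $\ell$ be large and steep, and let $\frac12\ell^{1/100}\le w\le\ell^{1/100}$. Put $z_j:=q(\ell+j)-q(\ell)$, $d:=z_{3w}$ and $d_i:=z_{iw}-z_{(i-1)w}$ for $i=1,2,3$. Assume that
\begin{equation}\label{eq:back}
q(\ell)-q(\ell-w^5)\ge4w^3d .
\end{equation}
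Then $d_3\ge(1-Cw^{-2})d_2$. If in addition $d_3\le(1+o(1))d_1$ as $\ell\to\infty$, then
\begin{equation}\label{eq:linear}
z_j-z_i=\frac{d_1}w\bigl(j-i+o(1+j-i)\bigr)\qquad\text{uniformly for real }w\le i\le j\le2w .
\end{equation}
\end{lemma}

\begin{proof}
\step1 Apply Proposition~\ref{prop:layer} with $\delta=w^3d$, $\alpha=\ell^{-1/5}$, $k=2w^5$ and $k^{1/2}\tau^{1/4}=c_1\delta$. Lemma~\ref{lem:width} and steepness give $\ell^{-10}\le\delta\le\alpha$. The variance of $Z$ is $V=cwd^2$. By~\eqref{eq:back} and~\eqref{eq:psi}, $\Pp(v(t,0)>-3\delta)\le e^{-\ell+w^5}$. Together with~\eqref{eq:Pi}, this gives $\mathcal E\le e^{-\ell-3w}/w$.

Put $\zeta:=d/w^2$. For $0\le j\le3w$ we have $\delta\alpha+|y_j-z_j|\le\delta\alpha+Cd^2\le\zeta$. Thus~\eqref{eq:sandwich} yields
\[
\Gamma(z_j+\zeta)\le(1+w^{-1})e^{-\ell-j},\qquad\Gamma(z_j-\zeta)\ge(1-w^{-1})e^{-\ell-j}.
\]
The function $\Gamma$ is the convolution of a nonnegative function with $p_V$. Hence $e^{z^2/(2V)}\Gamma(z)$ is the Laplace transform of a positive measure, and it is log-convex. Therefore,
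\[
\Upsilon(z):=-\log\Gamma(z)-\ell-\frac{(z-2d)^2}{2V}
\]
is concave, and it is strictly increasing on $(-\infty,2d]$. Moreover,
\[
\Upsilon(z_j-\zeta)\le j+C/w,\qquad\Upsilon(z_j+\zeta)\ge j-C/w .
\]

Let $0\le i\le j\le j'\le3w$ with $i<j'$, and put $\theta=(j-i+2C/w)/(j'-i)$. If $\theta\le1$, concavity gives
\[
\Upsilon((1-\theta)z_i+\theta z_{j'}+\zeta)\ge j+C/w\ge\Upsilon(z_j-\zeta).
\]
Consequently,
\begin{equation}\label{eq:C}
z_j-z_i\le\frac{j-i+2C/w}{j'-i}\,(z_{j'}-z_i)+\frac{2d}{w^2}.
\end{equation}
If $\theta>1$, this inequality is trivial.

\step2 The triples $(0,w,2w)$ and $(w,2w,3w)$ in~\eqref{eq:C} give $d_1\le d_2+Cd/w^2$ and $d_2\le d_3+Cd/w^2$. So $d\le4d_3$, and the first claim follows.

Under the additional assumption, $d_1\sim d_2\sim d_3$. Let $w\le i\le j\le2w$. The triples $(i,2w,3w)$ and $(0,w,j)$ give
\[
\frac{z_{3w}-z_i}{3w-i}\le(1+o(1))\frac{d_1}w,\qquad\frac{z_j}j\ge(1-o(1))\frac{d_1}w .
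\]
Insert the first bound in~\eqref{eq:C} for $(i,j,3w)$, and the second in~\eqref{eq:C} for $(0,i,j)$. These give the upper and lower bounds in~\eqref{eq:linear}.
\end{proof}

\subsection{Most levels are regular}
A sequence of pairs $(\ell,b)$ with $\ell\to\infty$ is \emph{regular} if $\ell$ is steep and
\begin{equation}\label{eq:regular}
q(\ell+j)-q(\ell)=b\,\bigl(j+o(1+|j|)\bigr)\qquad\text{uniformly for }|j|\le\ell^{1/200}.
\end{equation}
Lemma~\ref{lem:width} and steepness then imply, for large $\ell$,
\begin{equation}\label{eq:bsize}
\ell^{-11}\le b\le\ell^{-6/25}.
\end{equation}

\begin{proposition}\label{prop:regular}
There is a set $\cN$ satisfying~\eqref{eq:density} along which $(\ell_N,b_N)$ is regular. If $q$ is concave on a half-line, then $(\ell_N,b_N)$ is regular along all $N$.
\end{proposition}

\begin{proof}
Let $n$ be a large power of $2$. Put
\[
w=\lfloor n^{1/100}\rfloor,\qquad n_i=n+iw,\qquad\Delta_i=q(n_{i+1})-q(n_i).
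\]
All proportions below refer to the indices $0\le i\le n/w$.

\step1 Consider the condition
\begin{equation}\label{eq:forward}
q(n_{i+p})-q(n_i)\le pw\,n^{-3/10}\qquad\text{for all integers }p\ge1 .
\end{equation}
By Lemma~\ref{lem:apriori}, a violation requires $pw\le n$. Going from left to right, cover the indices that fail~\eqref{eq:forward} by disjoint violating intervals $[i,i+p)$. Since $q(3n)-q(n)\le Cn^{2/3}$, these indices have proportion $O(n^{-1/30})$.

Suppose that~\eqref{eq:forward} holds. For $\ell\in[n_i,n_{i+3}]$ and $j\ge w$, we have $q(\ell+j)-q(\ell)\le5jn^{-3/10}$. So every such $\ell$ is steep. Lemma~\ref{lem:width} also gives $n^{-11}\le\Delta_i\le1$.

\step2 Call $i$ \emph{good} if it satisfies~\eqref{eq:forward} and if~\eqref{eq:back} holds at $\ell=n_i$. Consider $w^4$ consecutive indices starting at $i_0$, and put $\Sigma_i=q(n_i)-q(n_{i_0})$. If one of them, $i$, satisfies~\eqref{eq:forward} but is not good, then
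\[
\Sigma_{i+3}\ge n^{-11}\qquad\text{and}\qquad\Sigma_{i+3}\ge\Bigl(1+\frac1{4w^3}\Bigr)\Sigma_i .
\]
The sequence $\Sigma_i$ is increasing and bounded by $Cn^{2/3}$. Hence this happens at most $Cw^3\log n$ times in the group. So the indices that are not good have proportion $O(w^{-1}\log n)$. The number of maximal runs of good indices, divided by $n/w$, obeys the same bound.

\step3 If $i-1,i,i+1$ are good, put $\lambda_i=\log(\Delta_{i+1}/\Delta_i)$. Lemma~\ref{lem:almostconvex} at $n_{i-1}$ gives $\lambda_i\ge-Cw^{-2}$. The sum of the $\lambda_i$ over one run telescopes and is at most $11\log n$. Markov's inequality for $\lambda_i+Cw^{-2}$ shows that $\lambda_i>w^{-1/2}$ for a proportion $O(w^{-1/2}\log^2n)$ of the indices. Therefore, all but a proportion $O(w^{-1/3})$ of the indices are good and satisfy $\Delta_{i+2}\le e^{2/\sqrt w}\Delta_i$.

For each $n$ and each such $i$, put in $\cN$ all $N$ with
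\[
n_{i+1}+w^{2/3}\le\log N\le n_{i+2}-w^{2/3}.
\]
The omitted values of $\log N$ in $[n,2n]$ have measure $O(n^{299/300})$, which proves~\eqref{eq:density}. By~\eqref{eq:linear}, $b_N\sim\Delta_i/w$, so $\ell_N-\log N=O(\log n)$. Since $\ell_N^{1/200}=O(w^{1/2})$, \eqref{eq:linear} gives~\eqref{eq:regular}.

\step4 Suppose that $q$ is concave on a half-line. Its slope at $\ell$ is then $O(\ell^{-1/3})$ by Lemma~\ref{lem:apriori}, so every large $\ell$ is steep. Take $w=\frac34(\log N)^{1/100}$ and $\ell=\log N-\frac32w$. Concavity gives $q(\ell)-q(\ell-w^5)\ge w^4d/3$ and $d_3\le d_1$. So~\eqref{eq:linear} holds, and we conclude as in Step~3.
\end{proof}

\section{The local profile and anti-clustering}\label{sec:local}

Fix a regular sequence $(\ell,b)$, and let $m=q(\ell)$. Put $\mu:=e^\ell\Pp$, and write $\mu[\,\cdot\,;B]$ for its integral over $B$. Define
\[
H(x):=\frac{h(b^2x)-m}b,\qquad E_j(z):=\Bigl\{\max_{[j,j+1]}H>z\Bigr\}.
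\]
Let $\mathcal B(x):=B(x)-|x|/2$, where $B$ is a standard two-sided Brownian motion. Define a measure on $C(\R)$ by
\[
\mu_\infty[\Psi]:=\int_\R e^{-a}\,\Ee\,\Psi(a+\mathcal B)\,da .
\]

\begin{proposition}\label{prop:local}
For every $z\in\R$, the following hold.
\begin{enumerate}[(i)]
\item The image under $H$ of the restriction of $\mu$ to $E_0(z)$ converges weakly to the restriction of $\mu_\infty$ to $\{g:\max_{[0,1]}g>z\}$, which is a finite measure.
\item $\displaystyle\lim_{K\to\infty}\limsup_{\ell\to\infty}\mu\Bigl(E_0(z)\cap\bigcup_{K\le|j|\le\ell^{25}}E_j(z)\Bigr)=0$.
\end{enumerate}
\end{proposition}

We work with the rescaled field $U(s,x):=b^{-1}v(t+b^4s,b^2x)$, $s\le0$. Thus $U(0,\cdot)=\psi(bH)/b$. Put
\[
T=\ell^{1/300},\quad V_r=\sqrt{r/\pi},\quad V=V_T,\quad D=C_1V,\quad R=\log^3\ell,\quad\eta=\ell^{-1/700},
\]
where $C_1=100/c_1^2$. Let $\Pi_*(a):=\mu[(U(0,0)-a)_+]$. Uniformly for $|a|\le T$,
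\begin{equation}\label{eq:exp}
\mu(U(0,0)>a)=e^{-a+o(1+|a|)},\qquad\Pi_*(a)=e^{-a+o(1+|a|)}.
\end{equation}
The first relation follows from~\eqref{eq:regular}. For the second, integrate the tail up to $y_j/b$ with $j=\ell^{1/200}$, and bound the rest by~\eqref{eq:Pi}. By~\eqref{eq:past}, for all $s\le0$ and $r\ge0$,
\begin{equation}\label{eq:past2}
\mu[P_r(U(s)-a)_+(x)]\le\Pi_*(a),\qquad\mu\bigl(P_rU(s)(x)>-2D\bigr)\le e^{3D}.
\end{equation}

\subsection{Flatness of the earlier contribution}
Put $f:=U(-T,\cdot)$, $S:=R^2$, $X:=P_{T-1}f$ and $Y:=P_SX(0)$. Define the event
\[
G:=\bigl\{-D/2\le Y\le-V/4,\quad P_S|X-Y|(0)\le\eta^{1/4},\quad P_{T-1+S}|f|(0)\le5T\bigr\}
\]
and the convex Lipschitz functions
\[
\phi_r(y):=\int_{-D}^D(y+z)_+\,p_{V_r}(z)\,dz,\qquad\phi:=\phi_T .
\]
If $y=-\theta V$, then $p_V(x-y)=p_V(y)e^{-\theta x-x^2/(2V)}$. Hence, uniformly for $1/5\le\theta\le2C_1/3$ and bounded $a$,
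\begin{equation}\label{eq:phi}
\phi^{(i)}(y-a)\sim\theta^{i-2}e^{-\theta a}p_V(y),\qquad i=0,1,2 .
\end{equation}

\begin{lemma}\label{lem:flat}
Uniformly for bounded $a$, we have $\mu[\phi(Y-a);G]=\Pi_*(a)+O(\eta^{1/3})$.
\end{lemma}

\begin{proof}
\step1 Fix $K$. We claim that, uniformly for $T/2\le r\le2T$ and $-K\le a\le\log\ell$,
\begin{equation}\label{eq:mass}
\mu[\phi_r(P_rU(-r)(0)-a)]=\Pi_*(a)+O(\ell^{-1/6}).
\end{equation}
Apply Proposition~\ref{prop:layer} with $\delta=bD$, $\alpha=\ell^{-1/5}$, $k=4D$ and $\tau=b^4r$. The choice of $C_1$ makes this admissible. The exceptional event is negligible by~\eqref{eq:Pi} and~\eqref{eq:exp}. Write $X'=P_rU(-r)(0)$, and let $Z'$ be the rescaled Gaussian term, of variance $V_r$. By~\eqref{eq:past2}, the event $\{X'>-2D,\ |Z'|>D\}$ is also negligible. Outside these two events,
\[
(U(0,0)-a-\ell^{-1/6})_+\le(X'+Z'-a)_+\mathbf 1_{\{|Z'|\le D\}}\le(U(0,0)-a+\ell^{-1/6})_+ .
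\]
Indeed, all three terms vanish if $X'\le-2D$, and part (ii) applies otherwise. Each term is at most $2T+(U(0,0)-T)_++(X'-T)_+$, so its integral over a negligible event is negligible. Since $\Pi_*$ has bounded slope on $[-K-1,\infty)$, integration gives~\eqref{eq:mass}.

\step2 For $|r-T|\le S$, the ratio $p_{V_r}/p_V$ is $1+O(S/\sqrt T)=1+o(\eta)$ on $[-D,D]$. So $\phi_r=(1+o(\eta))\phi$. Use~\eqref{eq:mass} at $r=T-1+S$ and at $r=T-1$. Lemma~\ref{lem:convex}, Jensen's inequality and stationarity give
\begin{align}
\Pi_*(a)-\eta&\le\mu[\phi(P_{T-1+S}U(-T+1-S)(0)-a)]\le\mu[\phi(Y-a)]\notag\\
&\le\mu[P_S\phi(X-a)(0)]=\mu[\phi(X(0)-a)]\label{eq:chain}\\
&\le\mu[\phi(P_{T-1}U(-T+1)(0)-a)]\le\Pi_*(a)+\eta .\notag
\end{align}
Thus Jensen's inequality loses at most $2\eta$.

\step3 Let $a$ be bounded. It remains to bound the integral of $\phi(Y-a)$ over $G^c$. There are four parts.

On $\{Y<-D/2\}$, we have $\phi(Y-a)\le2De^{-C_1D/18}\mathbf 1_{\{Y>-2D\}}$. This part is negligible by~\eqref{eq:past2}.

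The function $\phi$ is log-concave, being a convolution of log-concave functions. So~\eqref{eq:phi} gives $\phi'/\phi\le1/2$ on $[-V/3,\infty)$. With $a'=\log(1/\eta)$, we get from~\eqref{eq:chain} and~\eqref{eq:exp}
\[
\mu[\phi(Y-a);Y>-V/4]\le e^{a'/2}\mu[\phi(Y-a-a')]\le\eta^{1/2-o(1)} .
\]

Now let $-D/2\le Y\le-V/4$. Let $\omega$ be the even convex function with $\omega(0)=0$ and $\omega''=\mathbf 1_{[-1,1]}$. By~\eqref{eq:phi}, $\phi''\ge c\phi(Y-a)$ within distance one of $Y-a$. Taylor's formula and Jensen's inequality give
\[
P_S\phi(X-a)(0)-\phi(Y-a)\ge c\,\phi(Y-a)\,\omega\bigl(P_S|X-Y|(0)\bigr).
\]
By~\eqref{eq:chain}, the part where $P_S|X-Y|(0)>\eta^{1/4}$ contributes $O(\eta^{1/2})$.

Finally, on the same range of $Y$ we have $\phi(Y-a)\le1$. There, failure of the last condition in $G$ forces $P_{T-1+S}(f-T)_+(0)>T$. This event is negligible by~\eqref{eq:past2}.
\end{proof}

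For $r<r'$, completing the square gives $p_r(x-y)\le\sqrt{r'/r}\,e^{x^2/(2(r'-r))}p_{r'}(y)$. Hence, on $G$, for $-1/2\le s\le0$ and $|x|\le R$,
\[
|P_{T+s}f(x)-Y|\le P_{1+s}|X-Y|(x)\le CR\eta^{1/4},\qquad P_{T+s}|f|(x)\le CT .
\]
Let $Z(s,x)$ be the integral of $p_{s-r}(x-y)$ against the rescaled white noise over $-T\le r\le s$. It is independent of $f$ and has variance $V_{T+s}$. Apply Lemma~\ref{lem:moment} with $k=T$. The rescaled error is at most $CbT^2\le\eta$, and $e^{-T}\mu(G)$ is negligible. Thus, for each such $(s,x)$,
\begin{equation}\label{eq:onG}
|U(s,x)-Y-Z(s,x)|\le\eta^{1/5}\qquad\text{on $G$, outside a negligible event.}
\end{equation}

\subsection{Exclusion of thin peaks}
Call the multiples of $1/\lceil\ell^{56}\rceil$ \emph{grid points}. By Lemma~\ref{lem:modulus} and~\eqref{eq:bsize}, outside a negligible event,
\begin{equation}\label{eq:grid}
|U(0,x)-U(0,x')|\le\ell^{-1}(1+|U(0,x)|)\qquad\text{if }|x|,|x'|\le R\text{ and }|x-x'|\le\ell^{-56}.
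\end{equation}

\begin{lemma}\label{lem:thin}
For every $z$, we have $\mu(E_0(z)\setminus G)\to0$.
\end{lemma}

\begin{proof}
Fix $a$. By~\eqref{eq:onG} and Lemma~\ref{lem:flat}, for $-1/2\le s\le0$ and $|y|\le R$,
\[
\mu[(U(s,y)-a)_+;G]\ge\mu[\phi_{T+s}(Y-a-\eta^{1/5});G]-\eta\ge\Pi_*(a)-C\eta^{1/5}.
\]
The integral over the whole space is at most $\Pi_*(a)$, by~\eqref{eq:past2}. Therefore,
\begin{equation}\label{eq:offG}
\mu[(U(s,y)-a)_+;G^c]\le C\eta^{1/5}.
\end{equation}

Put $K=|z|+1$ and $\varepsilon=\log^{-5}\ell$. Apply Proposition~\ref{prop:layer}(i) at each grid point of $[0,1]$, with $\delta=Kb$, $\alpha=\ell^{-1/5}$, $k=\log^2\ell$ and $\tau=b^4\varepsilon$. The exceptional events are negligible. On $E_0(z)$, \eqref{eq:grid} gives a grid point $x$ with $U(0,x)>-K$, and hence $P_\varepsilon U(-\varepsilon)(x)>-2K$. Writing $p^*(y)=\max_{x\in[0,1]}p_\varepsilon(x-y)$, we obtain
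\[
\int p^*(y)\,(U(-\varepsilon,y)+2K+1)_+\,dy\ge1 .
\]
We have $\int p^*\le1+\varepsilon^{-1/2}$, and the integral of $p^*$ over $|y|>R$ tends to zero. Markov's inequality, \eqref{eq:offG} and~\eqref{eq:past2} give $\mu(E_0(z)\setminus G)\le C\varepsilon^{-1/2}\eta^{1/5}+o(1)\to0$.
\end{proof}

\subsection{The Gaussian computation}
\begin{proof}[Proof of Proposition~\ref{prop:local}]
Write $Z(x)=Z(0,x)$. This stationary Gaussian process has covariance $V-\gamma(x)$, where
\[
\gamma(x)=\int_0^T(p_{2s}(0)-p_{2s}(x))\,ds,\qquad0\le\frac{|x|}2-\gamma(x)\le\frac{Cx^2}{\sqrt T}.
\]
With probability at least $1-e^{-T}$, on $[-R,R]$ it is bounded by $T$ and varies by at most $\ell^{-1}$ over distances $\ell^{-56}$. Use~\eqref{eq:onG} at the grid points, and then~\eqref{eq:grid} and~\eqref{eq:psi}. On $G$, outside a negligible event, we get
\begin{equation}\label{eq:uniform}
\max_{|x|\le R}|H(x)-Y-Z(x)|\le2\eta^{1/5}.
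\end{equation}

\step1 We prove (i). Define a measure on $[1/4,C_1/2]$ by $\nu(d\theta)=\mu[p_V(Y);\,G,\,-Y/V\in d\theta]$. Lemma~\ref{lem:flat}, \eqref{eq:phi} and~\eqref{eq:exp} give
\[
\int\theta^{-2}e^{-\theta a}\,\nu(d\theta)\longrightarrow e^{-a}\qquad\text{for every }a .
\]
Hence $\nu$ converges weakly to the unit mass at $1$.

Write $Z=(1-\gamma/V)Z(0)+Z^\perp$. The process $Z^\perp$ is independent of $Z(0)$ and vanishes at $0$. Its increment from $x$ to $x'$ has variance at most $|x-x'|$, and it converges in law to $B$. Conditioning on $Y$ and on $a=Y+Z(0)$ gives
\begin{equation}\label{eq:tilt}
\mu[\Psi(Y+Z);G]=\int\nu(d\theta)\int_\R e^{-\theta a-a^2/(2V)}\,\Ee\,\Psi\bigl(a(1-\gamma/V)-\theta\gamma+Z^\perp\bigr)\,da .
\end{equation}
Let $\Psi$ be bounded and vanish unless $\max_{[0,1]}g>z-1$. For $a\ge0$, the integrand is $O(e^{-a/4})$. For $a<0$, a contribution requires $\max_{[0,1]}Z^\perp>z-1+|a|/2$, so the integrand is $O(e^{C|a|-ca^2})$. If $\Psi$ is continuous $\mu_\infty$-almost everywhere, dominated convergence gives the limit $\mu_\infty[\Psi]$. Now (i) follows from~\eqref{eq:uniform} and Lemma~\ref{lem:thin}.

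\step2 Let $G_j,Y_j$ be the translates of $G,Y$ by $j$, and put $A_j=E_j(z)\cap G_j$. We first treat $K\le|j|\le R-1$. By the domination in Step~1, we may restrict~\eqref{eq:tilt} to $|a|\le K'$, with an error that is uniformly small when $K'$ is large. On $[-R,R]$ we have $\theta\gamma(x)\ge|x|/16$. Gaussian concentration on unit intervals gives
\[
\Pp\Bigl\{\max_{K-1\le|x|\le R}\bigl(Z^\perp(x)-|x|/16\bigr)>z-1-K'\Bigr\}\le C_{K'}e^{-cK}.
\]
So the limit superior of $\mu(A_0\cap\bigcup_{K\le|j|\le R-1}A_j)$ tends to zero as $K\to\infty$.

\step3 We show that $A_0\cap A_j$ is negligible, uniformly in $|j|>R-1$. By~\eqref{eq:uniform}, it suffices to fix grid points $x\in[0,1]$ and $x'\in[j,j+1]$ and to treat the event
\[
G\cap G_j\cap\{Y+Z(x)>z-1,\ Y_j+Z(x')>z-1\}.
\]
Write $Z=Z_1+Z_2$, where $Z_2$ comes from the last $T'=\log^4\ell$ units of time. Put $V'=V_{T'}$. Chernoff's bound with parameter $\theta=-Y_j/V$ gives
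\[
\mu\bigl(G_j,\ Y_j+Z_1(x')>-V'/16\bigr)\le\sqrt{2\pi V}\int e^{V'(\theta/16-\theta^2/2)}\,\nu(d\theta)\le C\sqrt V e^{-V'/64},
\]
which is negligible. So we may assume that $Z_2(x')>V'/17$.

Write $Z_2(x')=\rho Z_2(x)+\xi$, with $\xi$ independent of $(f,Z_1,Z_2(x))$. Then $\xi$ has variance at most $V'$, and $0\le\rho\le e^{-(R-2)^2/(4T')}\le\ell^{-1}$. On $G$, we have $|Z_2(x)|\le T$ outside a negligible event. What remains has measure at most
\[
\mu(G,\ Y+Z(x)>z-1)\,\Pp(\xi>V'/18)\le Ce^{-cV'},
\]
which is negligible.

\step4 Call $j$ \emph{isolated} if $A_j$ occurs and no $A_i$ with $K\le|i-j|\le2\ell^{25}$ occurs. By Steps~2 and~3 and Lemma~\ref{lem:thin},
\[
\lim_{K\to\infty}\limsup_{\ell\to\infty}\mu(E_0(z),\ 0\text{ is not isolated})=0 .
\]
If $0$ is isolated and the event in (ii) occurs, then $E_j(z)\setminus G_j$ occurs for some $|j|\le\ell^{25}$. At most $K$ indices in $[-\ell^{25},\ell^{25}]$ are isolated. By stationarity,
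\begin{align*}
\sum_{|j|\le\ell^{25}}\mu(0\text{ isolated},\ E_j(z)\setminus G_j)&=\sum_{|j|\le\ell^{25}}\mu(-j\text{ isolated},\ E_0(z)\setminus G)\\
&\le K\mu(E_0(z)\setminus G).
\end{align*}
This tends to zero by Lemma~\ref{lem:thin}, and (ii) follows.
\end{proof}

\section{Proofs of the main results}\label{sec:pf}

\subsection{The limiting peak}
The following description is known; see~\cite{EI}. We include the proof to fix the constant.

\begin{lemma}\label{lem:peak}
Let $x_g$ denote the maximizer of $g$. The image of $\mu_\infty$ under the map $g\mapsto(x_g,\,g(x_g),\,g(x_g+\cdot)-g(x_g))$ is $\frac12\,dx\otimes e^{-y}dy\otimes\mathbf Q$.
\end{lemma}

\begin{proof}
The measure $\mu_\infty$ is invariant under reflection, and under translation by the Cameron--Martin formula. So its image is $dx\otimes e^{-y}dy\otimes\mathbf Q'$, where $\mathbf Q'$ is the reflection-invariant measure
\[
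\mathbf Q'(\cdot)=\Ee\bigl[e^{\max\mathcal B};\ x_{\mathcal B}\in[0,1),\ \mathcal B(x_{\mathcal B}+\cdot)-\max\mathcal B\in\cdot\,\bigr].
\]
We use Williams' path decomposition~\cite{Williams,RP}. The maximum of $\mathcal B$ on $[0,\infty)$ is exponential with mean one. Given that it equals $y$, its location has density $(y/x)p_x(y-x/2)$. The subsequent increments are independent of the preceding path and have the law of $-\mathcal R_+$.

The maximum on $(-\infty,0]$ is below $y$ with probability $1-e^{-y}$. Hence $\mathbf Q'$ has total mass
\[
\int_0^1\!\!\int_0^\infty(1-e^{-y})\frac yx\,p_x(y-x/2)\,dy\,dx=\int_0^1\!\!\int_\R\frac yx\,p_x(y-x/2)\,dy\,dx=\frac12 .
\]
Under $2\mathbf Q'$, the right half of the path is independent of the left half and has the law of $-\mathcal R_+$. By symmetry, $2\mathbf Q'=\mathbf Q$.
\end{proof}

\subsection{Localization and the Poisson limit}
Take $\cN$ from Proposition~\ref{prop:regular}, and put $(\ell,b)=(\ell_N,b_N)$. Then $m=a_N$, and $n:=\lfloor N/b^2\rfloor\sim2e^\ell$.

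\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Let $F:[0,1]\times\R\times C(\R)\to[0,1]$ be Lipschitz and vanish when its second argument is at most $z$. It suffices to show that the mean of the product of $1-F$ over the points tends to $\exp(-\int F\,dx\,e^{-y}dy\,d\mathbf Q)$. Let $\varepsilon_K$ be the limit superior in Proposition~\ref{prop:local}(ii) at level $z-1$.

\step1 Fix an integer $K\ge2$. For $g\in C(\R)$, let $x$ be its leftmost maximizer on $[-K,K]$, and put
\[
\Psi_K(s,g):=\mathbf 1_{[0,1)}(x)\,F(s,g(x),g(x+\cdot)-g(x)),\qquad\zeta_i:=\Psi_K(i/n,H(i+\cdot)).
\]
Note that $\zeta_i\zeta_j=0$ for $0<|i-j|<K$. Outside an event of probability $2\varepsilon_K+o(1)$, the maximizers above level $z$ that enter $\zeta_0,\dots,\zeta_{n-1}$ are exactly the rescaled peaks in $[0,N]$ above that level. Their mean number is bounded, and rounding changes each first coordinate by $O(1/n)$. So we may study $\prod_i(1-\zeta_i)$ instead.

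For $\mu_\infty$-almost every $g$, the maximizer on $[-K,K]$ is unique and differs from $0$ and $1$. At such $g$, the function $\Psi_K(s,\cdot)$ is continuous, uniformly in $s$. Proposition~\ref{prop:local}(i) gives $\max_i\Ee\zeta_i=O(e^{-\ell})$ and
\[
\sum_{0\le i<n}\Ee\zeta_i\longrightarrow2\int_0^1\mu_\infty[\Psi_K(s,\cdot)]\,ds .
\]
By Lemma~\ref{lem:peak}, the right side tends to $\int F\,dx\,e^{-y}dy\,d\mathbf Q$ as $K\to\infty$.

\step2 Let $I_i=b^2i+[-\ell^2,\ell^2]$. Define $\zeta_i'$ like $\zeta_i$, with $H(i+\cdot)$ replaced by
\[
\frac{u^{I_i}(t,b^2(i+\cdot))-M}{b\,\sigma(M)} .
\]
By Lemmas~\ref{lem:loc} and~\ref{lem:apriori} and~\eqref{eq:psi}, this function is within $o(1)$ of $\psi(bH(i+\cdot))/b$ on $[-b^{-2},b^{-2}]$, outside a negligible event. Off that event, $\zeta_i'\ne0$ implies $E_i(z-1)$. Proposition~\ref{prop:local}(i) and the continuity in Step~1 give $\max_i\Ee|\zeta_i-\zeta_i'|=o(e^{-\ell})$. So we may replace every $\zeta_i$ by $\zeta_i'$.

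\step3 By~\eqref{eq:bsize}, $\zeta_i'$ is independent of $(\zeta_j':j<i-\ell^{25})$. Put $\chi_i=\min(1,\sum_{i-\ell^{25}\le j<i}\zeta_j')$. Telescoping gives
\[
\Bigl|\Ee\prod_i(1-\zeta_i')-\prod_i(1-\Ee\zeta_i')\Bigr|\le\sum_i\Bigl|\operatorname{Cov}\Bigl(\zeta_i',\prod_{j<i}(1-\zeta_j')\Bigr)\Bigr|\le\sum_i\bigl(\Ee[\zeta_i'\chi_i]+\Ee\zeta_i'\,\Ee\chi_i\bigr).
\]
The products of means contribute $O(\ell^{25}e^{-\ell})$. In the other terms, the indices with $i-j<K$ contribute $o(1)$, since $\zeta_i\zeta_j=0$. The indices with $i-j\ge K$ contribute at most $2\varepsilon_K+o(1)$. Let $N\to\infty$ and then $K\to\infty$. This proves Theorem~\ref{thm:poisson}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
Split the event according to the interval $[i,i+1)$ that contains the leftmost maximizer of $H$ on $[0,A/b^2]$. The indices within distance $K$ of the endpoints contribute $O(Ke^{-\ell})$. For any other $i$, we may use the maximizer on $[i-K,i+K]$ instead, with an error of at most $(\varepsilon_K+o(1))e^{-\ell}$. Apply Proposition~\ref{prop:local}(i) and Lemma~\ref{lem:peak}, and let $K\to\infty$. The probability is asymptotic to $\frac12Ab^{-2}e^{-\ell-z}$. Both claims now follow from~\eqref{eq:exp} and~\eqref{eq:ab}.
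\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gumbel}]
The claims about $\cN$ and $b_N$ are in Proposition~\ref{prop:regular} and~\eqref{eq:bsize}. By Proposition~\ref{prop:tail}, the probability that $h$ exceeds $a_N+b_Nz$ on $[0,1]\cup[N-1,N]$ tends to zero. Outside this event, $\mathcal M_N>a_N+b_Nz$ if and only if some peak in $[0,N]$ exceeds this level. Theorem~\ref{thm:poisson} gives the limit $e^{-e^{-z}}$.
\end{proof}

\subsection{The minimum of the KPZ equation}
\begin{proof}[Proof of Theorem~\ref{thm:KPZ}]
Applied to $-u$, the definition of $h$ gives $h=-\log u(t,\cdot)$. We show that $q$ is concave. Let $(e_j)$ be an orthonormal basis of $L^2([0,t]\times\R)$ consisting of bounded continuous functions. Put $\xi_j=W(e_j)$ and $\beta_j=\int_0^te_j(t-s,B(s))\,ds$, with $B$ independent of $W$. Then
\[
u_n:=\Ee[u(t,0)\mid\xi_1,\dots,\xi_n]=\Ee_B\exp\sum_{j\le n}\bigl(\xi_j\beta_j-\tfrac12\beta_j^2\bigr);
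\]
compare~\cite{QRV}. Indeed, multiply either side by $\exp(W(e)-\|e\|_2^2/2)$, with $e$ in the span of $e_1,\dots,e_n$. By the Cameron--Martin and Feynman--Kac formulas, both products have mean $\Ee_B\exp\int_0^te(t-s,B(s))\,ds$.

By H\"older's inequality, $\log u_n$ is convex in $\xi$. So $\{(\xi,m):\log u_n(\xi)\le-m\}$ is convex. By Pr\'ekopa's theorem on marginals of log-concave functions~\cite{Prekopa}, $m\mapsto\Pp(-\log u_n\ge m)$ is log-concave. Since $u_n\to u(t,0)$ almost surely, so is $m\mapsto\Pp(h(0)>m)$. Hence $q$ is concave, and all the limits hold along all $N$.

Pu~\cite[Theorem 1.2]{Pu} proved that
\[
\log\Pp(\log u(t,0)<-m)\sim-\frac{8\sqrt2}{15\pi\sqrt t}\,m^{5/2}.
\]
This says that $q(\ell)\sim\gamma_t\ell^{2/5}$. By concavity, the slope of $q$ is asymptotic to $\frac25\gamma_t\ell^{-3/5}$. This gives $b_N$. It also gives $a_N-q(\log N)$, since $\ell_N-\log N\sim\frac65\log\log N$.
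\end{proof}

\appendix
\section{Monotonicity in the convex order}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
Consider the finite system
\[
dU_i=\frac{U_{i+1}-2U_i+U_{i-1}}{2\varepsilon^2}\,ds+\varepsilon^{-1/2}\sigma(U_i)\,dB_i,\qquad|i\varepsilon|<A,
\]
with independent Brownian motions $B_i$, and with initial and boundary values $u_0$. As $\varepsilon\to0$, it converges in $L^2(\Pp)$, uniformly in space, to the solution on $[-A,A]$ with boundary values $u_0$~\cite{Gyongy}. As $A\to\infty$, the Dirichlet heat kernels increase to $p$. Gronwall's lemma with the weight $e^{-|x|}$ then gives pointwise $L^2(\Pp)$ convergence to $u$, with uniformly bounded second moments. So it suffices to show that $\Ee F(U(s))$ is nondecreasing for $F(y)=\phi(c+\sum_ic_iy_i)$ with all $c_i\ge0$.

Such an $F$ lies in the cone $\mathcal C$ of Lipschitz functions that satisfy
\[
F(y+y'+y'')-F(y+y')-F(y+y'')+F(y)\ge0
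\]
for all vectors $y',y''$ with nonnegative entries. It is enough to check this inequality for $y',y''$ along coordinate axes.

The drift alone generates affine maps with nonnegative matrices. These preserve $\mathcal C$ and fix the constant vector $\mathbf u_0$. The noise at a single site $i$ also preserves $\mathcal C$. This is immediate if neither direction is $i$. If exactly one is $i$, it holds because one-dimensional diffusions preserve monotone functions. If both are $i$, it holds because driftless one-dimensional diffusions with Lipschitz coefficient preserve convex functions~\cite{Hobson,JT}. By the Trotter formula, the semigroup $\mathcal T_s$ of the system preserves $\mathcal C$, as in~\cite{CFG}.

By Jensen's inequality, each noise step can only increase a function in $\mathcal C$. The Trotter formula therefore gives $\mathcal T_sF'(\mathbf u_0)\ge F'(\mathbf u_0)$ for every $F'\in\mathcal C$. Taking $F'=\mathcal T_{s'}F$, we obtain $\mathcal T_{s+s'}F(\mathbf u_0)\ge\mathcal T_{s'}F(\mathbf u_0)$.
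\end{proof}

\section{Auxiliary moment estimates}\label{app:aux}

\subsection{Linearization}
\begin{proof}[Proof of Lemma~\ref{lem:moment}]
All norms $\|\cdot\|_k$ in this proof are conditional on $\mathcal F_s$. Let $g(r,\cdot)=P_{r-s}g_0$ with $g_0\ge0$. As a function of $y$, the product $p_{t'-r}(x-y)p_{r-s}(y-y')$ equals $p_{t'-s}(x-y')$ times a Gaussian density of variance $(r-s)(t'-r)/(t'-s)$. By Minkowski's inequality,
\begin{align}
\int_s^{s'}\!\!\int p_{t'-r}(x-y)^2g(r,y)^2\,dy\,dr&\le g(t',x)^2\int_s^{s'}\Bigl(\frac1{r-s}+\frac1{t'-r}\Bigr)^{1/2}dr\notag\\
&\le4\sqrt{s'-s}\;g(t',x)^2 .\label{eq:kernel}
\end{align}

Take $g_0=|v(s)|+\beta$, and consider the Picard iterates for $v$ on $[s,s']$. Suppose that one of them has norm at most $Ag$. We use $|\tilde\sigma(y)|\le1+L|y|$, the Burkholder inequality with constant $2\sqrt k$, and~\eqref{eq:kernel}. The next iterate has norm at most
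\[
g+4\beta(1+LAg)\le(5+4L\beta A)g .
\]
With $A=10$ and $c_0=1/(8L)$, induction gives $\|v(r,y)\|_k\le10g(r,y)$ on $[s,s']$. Since $|\tilde\sigma(y)-1|\le L|y|$, the same inequalities give
\[
\|X_{s'}-X_s-Z_{s,s'}\|_k\le40L\beta(\beta+Q_s),\qquad\|Z_{s,s'}\|_k\le4\beta .
\]
Markov's inequality completes the proof.
\end{proof}

\subsection{Localization and the a priori tail}
The standard estimates $\|u^I(s,x)\|_k\le C_k$ and $\|u^I(t,x)-u^I(t,y)\|_k\le C_k|x-y|^{1/2}$ hold uniformly in $I$ and $s\le t$, including for $I=\R$. By Kolmogorov's theorem, the $\frac14$-H\"older seminorm of $u^I(t,\cdot)$ on $[-1,1]$ has bounded mean. So, outside probability $Ce^{-3\ell}$,
\begin{equation}\label{eq:fine}
|u^I(t,x)-u^I(t,y)|\le e^{-2\ell}\qquad\text{for }x,y\in[-1,1]\text{ with }|x-y|\le e^{-20\ell}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
Put $\mathcal D(s)=\sup_xe^{2\operatorname{dist}(x,I^c)}\|u(s,x)-u^I(s,x)\|_2^2$, which is bounded on $[0,t]$. We have $\int p_r(y)^2e^{2|y|}dy\le Cr^{-1/2}$ for $r\le t$. So the It\^o isometry gives
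\[
\mathcal D(s)\le C\int_0^s(s-r)^{-1/2}(1+\mathcal D(r))\,dr .
\]
Gronwall's lemma proves the first claim. The second follows from a union bound on a grid of mesh $e^{-20\ell}$ and~\eqref{eq:fine}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
\step1 Fix $m$, and apply Lemma~\ref{lem:moment} on $[t-\tau,t]$ at $x=0$. As $\tau\to0$, $Q_{t-\tau}\to|v(t,0)|$ in probability. The density of $Z_{t-\tau,t}$ is bounded by $C\tau^{-1/4}$. Splitting according to whether $Q_{t-\tau}\le\varepsilon$ and letting $\tau\to0$, we get $\Pp(v(t,0)=0)\le2e^{-k}+C\sqrt k\,\varepsilon$. Let $\varepsilon\to0$ and then $k\to\infty$. So there are no atoms.

\step2 Let $n$ be a large integer, $I=[-n^2,n^2]$, $\tau=t/n$ and $M_j=\Theta^{-1}(j)$. Let $\tau_j$ be the first time at which $\max_Iu^I$ reaches $M_j$. Outside $I$, the field $u^I$ solves the heat equation and tends to $u_0$ at infinity. So $u^I(\tau_j,\cdot)\le M_j$ on $\R$. By the strong Markov property and the comparison principle~\cite{Mueller,Shiga}, after time $\tau_j$ the field $(u^I-M_j)/\sigma(M_j)$ lies below a solution $\bar v$ that starts from $0$ and has coefficient bounded by $1+L|\bar v|$.

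Take $k=\beta^2\tau^{-1/2}$, where $\beta\le c_0$ is a small constant. The proof of Lemma~\ref{lem:moment} gives $\|\bar v\|_k\le C$ up to time $\tau$. Burkholder's inequality then gives
\[
\|\bar v(s,x)-\bar v(s',x')\|_k\le C\sqrt k\,\bigl(|s-s'|^{1/4}+|x-x'|^{1/2}\bigr).
\]
By dyadic chaining, the supremum of $\bar v$ over $[0,\tau]\times[x,x+\sqrt\tau]$ has $L^k$ norm at most $C\beta$, with $C$ independent of $k\ge12$. Choose $\beta$ so that $C\beta\le e^{-L-1}$. Since $(M_{j+1}-M_j)/\sigma(M_j)\ge e^{-L}$, on $\{\tau_j<\infty\}$ we get
\[
\Pp(\tau_{j+1}-\tau_j\le\tau\mid\mathcal F_{\tau_j})\le Cn^3e^{-c\sqrt n}.
\]

If $\tau_{2n}\le t$, at least $n$ of the first $2n$ increments are at most $\tau$. Hence $\Pp(\tau_{2n}\le t)\le4^n(Cn^3e^{-c\sqrt n})^n$. Finally, $M_{2n+1}-M_{2n}\ge ce^{-2Ln}$, while $\|u(t,0)-u^I(t,0)\|_2\le Ce^{-n^2}$. Thus $\Pp(h(0)>2n+1)\le Ce^{-cn^{3/2}}$. This gives the upper bound on $q$. The lower bound is $q(\ell)\ge q(1)$.
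\end{proof}

\subsection{A modulus of continuity at a steep level}
\begin{proof}[Proof of Lemma~\ref{lem:modulus}]
Put $\tau=\ell^{-56}$, $k=\ell^2$ and $\beta=\ell^{-13}$. Let $f=v(t-\tau,\cdot)$, $X=P_\tau f$ and $Q=P_\tau|f|$. By Lemma~\ref{lem:moment} and a union bound, outside a negligible event,
\[
|v(t,x)-X(x)|\le C_0\beta(1+Q(x))
\]
at every point of a grid of mesh $e^{-20\ell}$ in $[-1,1]$.

Let $p^*(y)=\max_{|x|\le1}p_\tau(x-y)$. By~\eqref{eq:past}, $\int p^*(f-1)_+$ has mean at most $C\tau^{-1/2}\Pi(1)$. By~\eqref{eq:Pi}, it is at most $1$ outside a negligible event. Then $Q\le4-X$ on $[-1,1]$, and so $1+Q(x)\le C(1+|v(t,x)|)$ on the grid.

Let $x,x'\in[-1,1]$ with $|x-x'|\le2\tau$. Considering $|x-y|\le\ell\sqrt\tau$ and its complement separately, we find
\[
|p_\tau(x'-y)-p_\tau(x-y)|\le\beta p_\tau(x-y)+e^{-\ell^2/8}e^{-|y|}.
\]
By~\eqref{eq:psi} and Lemma~\ref{lem:apriori}, $\Ee|f(y)|\le e^{C\ell^{2/3}}$. So $e^{-\ell^2/8}\int e^{-|y|}|f(y)|\,dy\le\beta$ outside a negligible event. Then both $X$ and $Q$ change by at most $\beta(1+Q(x))$ between $x$ and $x'$. Hence $|v(t,x)-v(t,x')|\le C\beta(1+|v(t,x)|)$ for grid points within distance $2\tau$. Since $\sigma(M)^{-1}\le e^{C\ell^{2/3}}$, \eqref{eq:fine} extends this bound to all points within distance $\tau$.
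\end{proof}

\end{document}
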